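\documentclass[11pt,a4paper]{article}
\usepackage[margin=27mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{algorithm}
\usepackage{algorithmic}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\eps}{\varepsilon}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\opt}{\mathrm{opt}}
\newcommand{\lp}{\mathrm{lp}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Var}{\mathrm{Var}}
\newcommand{\inn}{\mathrm{in}}
\newcommand{\out}{\mathrm{out}}
\newcommand{\head}[1]{\medskip\noindent\textbf{#1}\par\nopagebreak\noindent\ignorespaces}

\title{A $(31/18+\eps)$-Approximation Algorithm for\\
Integral Multicommodity Flows in Trees}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the problem of routing as many integral units of flow as possible
between prescribed pairs of vertices in a tree with integer edge capacities.
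Garg, Vazirani and Yannakakis proved in the 1990s that this problem is
MAX SNP-hard and gave a $2$-approximation algorithm, whose ratio has remained
the best known.
We give a randomized polynomial-time $(31/18+\eps)$-approximation algorithm for
every fixed $\eps>0$ and arbitrary capacities, where $31/18<1.723$.
We root the tree and place a blocking flow in each subtree that hangs from an
edge of small capacity.
A two-for-one exchange shows that such a flow is either large or leaves room for
many ends of the optimal paths that leave the subtree.
The algorithm fills this room gradually, by repeatedly replacing the flows in a
small random collection of subtrees with flows drawn from a linear program.
It returns the better of the resulting flow and a flow obtained from a
matching problem.
\end{abstract}

\section{Introduction}

With one source and one sink, integer capacities guarantee an integral maximum
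flow, and a cut certifies its optimality.
Both properties are lost when several commodities share a network, even if the
network is a tree.
In the \emph{maximum integral multicommodity flow problem in trees}, we are
given a tree with integer edge capacities and a list of pairs of vertices.
We wish to send an integer amount between each pair, within the capacities, so
that the total amount is maximum.
On stars, this is the maximum $b$-matching problem.

Garg, Vazirani and Yannakakis~\cite{GVY} solved the case of unit capacities in
polynomial time and proved that the problem is MAX SNP-hard with capacities $1$
and $2$.
They also gave a $2$-approximation algorithm, which finds a flow together with a
\emph{multicut}, a set of edges separating all the pairs, whose capacity is at
most twice the flow value.
No better ratio can be certified by multicuts.
For example, in a star with $k$ unit edges in which every two leaves form a
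pair, a maximum integral flow has value $\lfloor k/2\rfloor$ and a minimum
multicut has $k-1$ edges.

Later work has mostly addressed the version with weights on the pairs.
Cheriyan, Jord\'an and Ravi~\cite{CJR} rounded half-integral flows with a loss
of a factor $3/2$.
Chekuri, Mydlarz and Shepherd~\cite{CMS} obtained ratio $4$ in general, and
Harb~\cite{Harb} recently improved this to $5/2$.
K\"onemann, Parekh and Pritchard~\cite{KPP} obtained ratio $1+O(1/\mu)$ when
every capacity is at least $\mu$.
For the unweighted problem with arbitrary capacities, the ratio $2$ is still
listed as the best known in the overview of November 2026 by
Fiorini \emph{et al.}~\cite[Table~1]{FLPP}.

In this paper, we break this barrier with a randomized
$(31/18+\eps)$-approximation algorithm that runs in polynomial time for every
fixed $\eps>0$.

We take the term ``blocking flow'' from the linear-time algorithm of Xiao and
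Nagamochi~\cite{XN} for the multiterminal case, in which every two terminals
form a pair.
They summarize a rooted subtree by its \emph{blocking flows} and by what these
flows can pass through the parent edge, and they trade one path inside the
subtree for two paths that leave it.
In their case, the amounts that can be passed form an interval of integers of
one parity.
For general pairs it matters which vertices the leaving paths come from, and we
describe what can be passed by a laminar matroid.
We use an inequality that resembles their trade: each path of a blocking flow costs an
optimal flow at most two items, an item being a path inside the subtree or an
end of a path that leaves it.
This is a local form of the analysis in~\cite{GVY}.
It shows that a blocking flow that is not already large leaves many optimal
paths unobstructed at one end, and our main lemma turns such ends into flow.

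We use several other known ideas.
Cutting a tree into pieces with small branches, and balancing the paths inside
the branches against those between them, comes from the work on tree
augmentation by Adjiashvili~\cite{Adj} and Fiorini \emph{et al.}~\cite{FGKS}.
We choose the sizes of branches by shifting~\cite{Baker}.
We merge matchings along short alternating pieces as Chekuri, Vondr\'ak and
Zenklusen~\cite{CVZ} do.
Our small random steps, and the bound on collisions within a step, are modelled
on the continuous greedy method and the correlation gap argument of
Calinescu \emph{et al.}~\cite{CCPV}.

The paper proceeds as follows.
Section~\ref{sec:pre} fixes notation and states the known results that we need.
Section~\ref{sec:tree} reduces the problem to normal instances and defines
blocking flows.
Section~\ref{sec:basic} proves the two-for-one inequality and shows how to add
a nearly maximum number of paths between branches.
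Section~\ref{sec:main} proves the main lemma, which describes one random step.
Section~\ref{sec:alg} presents the algorithm and derives its ratio, and
Section~\ref{sec:concl} closes with some remarks.

\section{Preliminaries}\label{sec:pre}

This section collects our notation and three known theorems.
For a real $a$, let $a^+=\max\{a,0\}$.

\head{Trees and Instances}
An instance $I=(G,\PP,c)$ consists of a tree $G=(V,E)$, a family $\PP$ of paths
in $G$ with at least one edge each, and nonnegative integer capacities $c(e)$,
$e\in E$, written in binary.
Unless we say otherwise, a path means a member of $\PP$.
For a vector $x$ on $\PP$ and $N\subseteq\PP$, let $x(N)=\sum_{P\in N}x(P)$ and
$|x|=x(\PP)$.
We identify a set or a multiset of paths with its vector of multiplicities.

\head{Flows}
The \emph{load} $\ell_x(e)$ of a vector $x\geq0$ on an edge $e$ is the sum of
$x(P)$ over the paths $P$ that use $e$.
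We call $x$ a \emph{fractional flow} if $\ell_x\leq c$, and a \emph{flow} if it
is also integral.
Its \emph{value} is $|x|$.
Let $\opt=\opt(I)$ and $\lp=\lp(I)$ be the maximum values of a flow and of a
fractional flow.
An upper bound on the amount sent along a path can be expressed by extending
the path with a new pendant edge, so our result covers such bounds too.
A multicut bounds the value of every fractional flow, and hence the algorithm
of~\cite{GVY} gives the following.

\begin{theorem}[\cite{GVY}]\label{thm:gvy}
Every instance satisfies $\lp\leq2\,\opt$.
\end{theorem}

\head{Matchings and Polytopes}
The next theorem is due to Edmonds and Johnson; see
also~\cite[Chapter~36]{Sch}.

\begin{theorem}[\cite{EJ}]\label{thm:ej}
Let $M$ be an integer matrix in which the absolute values in each column sum to
at most $2$, and let $a$ and $u$ be integer vectors.
Any linear function can be maximized in polynomial time over the integer
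vectors $z$ with $Mz=a$ and $0\leq z\leq u$.
\end{theorem}

We also use a standard consequence of the equivalence of optimization and
separation.

\begin{theorem}[\cite{GLS}]\label{thm:gls}
Suppose that linear functions can be maximized in polynomial time over a family
$\mathcal F$ of $0$-$1$ vectors.
Then, in polynomial time, one can maximize a linear function over the points of
the convex hull of $\mathcal F$ that satisfy a given list of linear
inequalities, and write the optimal point as a convex combination of members of
$\mathcal F$.
\end{theorem}

\section{Normal Tree Instances}\label{sec:tree}

This section restricts the form of an instance and introduces the objects on
which the algorithm works.
Fix $\eps>0$ such that $L=1/\eps$ is an integer with $L\geq10$, and let
$\Lambda=60L^8$.
The constants hidden by $O(\cdot)$ are absolute.
Polynomial time means polynomial time for fixed $\eps$.

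\head{Rooted Trees and Branches}
Let $G$ be rooted.
A vertex is \emph{below} an edge $e$ if it is the lower endpoint of $e$ or a
descendant of that endpoint.
Thus a path uses $e$ if and only if exactly one of its ends is below $e$.
Let $I_e$ be the instance formed by the paths with both ends below $e$.
The \emph{apex} of a path is its vertex nearest to the root.

Let $K\geq1$, and let $e$ be an edge with $c(e)\leq K$ such that all other
edges between $e$ and the root have capacity greater than $K$.
The edge $e$ and the subtree below it form a \emph{$K$-branch} with \emph{top
edge} $e$.
A vertex lies in this branch if it is below $e$.
The edges in no $K$-branch form the \emph{$K$-trunk}, and their capacities
exceed $K$.
The $K$-branches are disjoint, and for $K\leq K'$ each of them is contained in
a $K'$-branch.

A rooted instance, given with integers $K_i=\Lambda^iK_0$ for $0\leq i\leq L^2$,
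where $\Lambda\leq K_0\leq\Lambda^{L^3}$, is called \emph{normal} if it
satisfies the following conditions.
\begin{enumerate}
\item[(N1)] Each end of a path is a leaf other than the root, is incident to an
edge of capacity $1$, and is an end of no other path.
\item[(N2)] $\lp(I_e)<L\,c(e)$ for every edge $e$.
\item[(N3)] The two ends of each path lie either in the same $K_0$-branch or in
different $K_{L^2}$-branches.
\end{enumerate}
By (N1), every flow is a set of paths, and every end lies in exactly one
$K$-branch for each $K\geq 1$.

\begin{lemma}\label{lem:normal}
Let $\rho\leq2/3$.
If a flow of expected value at least $\rho\cdot\opt$ can be found in polynomial
time in normal instances, then a flow of expected value at least
$(1-3\eps)\rho\cdot\opt$ can be found in polynomial time in all instances.
\end{lemma}

\begin{proof}
Let $n=|V|$.
A basic optimal fractional flow has fewer than $n$ positive entries.
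If $\lp\geq3n$, then rounding it down gives a flow of value at least
$\frac23\lp$, and we are done.
Otherwise $\opt<3n$.
We replace each path by $3n$ copies and extend each copy at both ends with new
pendant edges of capacity $1$.
This preserves $\opt$.
Rooting the tree at an original vertex gives (N1).

While some edge violates (N2), choose such an edge $e$ with no other violating
edge below it.
Delete $e$ and the paths that use it, and set the subtree below $e$ aside as a
separate instance, rooted at the lower endpoint of $e$.
The new pendant edges are never chosen, so all resulting pieces satisfy (N1)
and (N2).
The capacity of a deleted edge is at most $\eps$ times the fractional optimum of
the piece set aside with it.
Since the pieces are edge-disjoint, the deleted capacities sum to at most
$\eps\cdot\lp\leq2\eps\cdot\opt$ by Theorem~\ref{thm:gvy}.
Hence the optima of the pieces sum to at least $(1-2\eps)\opt$.

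In each piece, try $K_0=\Lambda^{1+rL^2}$ for $r=0,1,\ldots,L-1$, and delete
the paths that violate (N3).
These have their ends in different $\Lambda^{1+rL^2}$-branches but in the same
$\Lambda^{1+(r+1)L^2}$-branch, so a path is deleted for at most one $r$.
For some $r$, the optimum of the piece therefore drops by at most an $\eps$
fraction.
Deleting paths preserves (N1) and (N2).
We solve the $L$ normal instances of each piece, keep the best flow, and take
the union over the pieces.
\end{proof}

From now on the instance is normal, and a \emph{branch} means a $K_i$-branch
for some $i$.
A path is \emph{inner} in the first case of (N3) and \emph{outer} in the second.
For a set $A$ of paths, $A^\inn$ and $A^\out$ denote its inner and outer paths.
An inner path uses neither a top edge of a branch nor an edge of a $K_i$-trunk.
An outer path has at most one end in any branch.

\head{Blocking Flows}
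Scan the inner paths in non-increasing order of the depths of their apexes, and
select a path whenever the capacities allow it to join those already selected.
We call the resulting flow $B$ the \emph{blocking flow}.
Within each $K_0$-branch, this is the greedy routing of~\cite{GVY}.

\head{Token Sets}
We describe what a branch $H$ can pass through its top edge by means of
\emph{tokens}, each of which is placed on a vertex in $H$.
A vertex may hold several tokens, and $Z+Z'$ denotes the disjoint union of token
sets.
Let $Z[e]$ be the number of tokens of $Z$ below $e$.
For a nonnegative integer function $d$ on the edges, $Z$ \emph{fits} $d$ in $H$
if $Z[e]\leq d(e)$ for every edge $e$ of $H$.
The fitting subsets of a token set are the independent sets of a laminar
matroid.
Hence the maximum size of a fitting subset of $Z$, called the \emph{rank} of
$Z$, is a monotone submodular function of $Z$.

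Let $\partial_HA$ be the set of ends in $H$ of the paths in $A^\out$, regarded
as tokens.
Then
\begin{equation}\label{eq:load}
\ell_A(e)=\ell_{A^\inn}(e)+(\partial_HA)[e]\qquad\text{for every edge $e$ of $H$.}
\end{equation}

\section{Basic Properties of Blocking Flows and Outer Paths}\label{sec:basic}

This section proves four lemmas.
The first is the two-for-one inequality, which says that the blocking flow pays
for everything that it obstructs.

\begin{lemma}\label{lem:block}
Let $A^*$ be a flow with $\alpha$ inner paths and $\beta$ outer paths.
There is a set $F$ of ends of outer paths of $A^*$ such that
\begin{enumerate}
\item[\rm(i)] in every branch $H$, the set $F\cap H$ fits $c-\ell_B$; and
\item[\rm(ii)] $\alpha+(2\beta-|F|)\leq2|B|$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix a $K_0$-branch $b$ and follow the scan of its inner paths.
Let $B'$ be the set of paths selected so far in $b$.
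We maintain a set $R$, which initially consists of the paths of $A^*$ with an
end in $b$.
The invariant is that $R$ contains no scanned path and that $B'\cup R$ obeys
the capacities in $b$.

Let $P$ be the next scanned path.
If $P\in R$, then $P$ is selected by the invariant, and we move it from $R$ to
$B'$.
If $P$ is not selected, then nothing changes.
Suppose that $P\notin R$ is selected.
Then only edges of $P$ become overloaded, each by one unit.
Split $P$ at its apex $v$ into two parts and treat them in turn.
If a part has an overloaded edge, let $e$ be the lowest one.
Since the selected paths alone obey the capacities, some $Q\in R$ uses $e$.
The path $Q$ is outer or not yet scanned, so its apex is not deeper than $v$.
Hence $Q$ uses every edge from $e$ up to $v$, and deleting $Q$ from $R$ removes
all overloads on this part.

Thus each selected path removes at most two members from $R$.
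At the end $R$ has only outer paths, and we put their ends in $b$ into $F$.
The initial sizes of $R$ over all $K_0$-branches sum to $\alpha+2\beta$, which
proves (ii).
On the edges of $K_0$-branches, (i) is the invariant.
On the other edges of a branch, $\ell_B$ vanishes and (i) holds because $A^*$ is
a flow.
\end{proof}

The next lemma is a form of the known fact that laminar matroids are strongly
base orderable (see~\cite{Sch}).

\begin{lemma}\label{lem:pair}
Let $X$ and $X'$ be token sets, regarded as disjoint, that both fit $d$ in a
branch $H$.
In polynomial time one can find a matching between $X$ and $X'$ such that
\begin{enumerate}
\item[\rm(i)] every subset of $X+X'$ that contains no matched pair fits $d$; and
\item[\rm(ii)] the set $U$ of unmatched tokens of $X'$ has size $(|X'|-|X|)^+$,
and satisfies $U[e]\leq(X'[e]-X[e])^+\leq d(e)-X[e]$ for every edge $e$ of $H$.
\end{enumerate}
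\end{lemma}

\begin{proof}
Process the vertices from the bottom up.
At a vertex $v$, match unmatched tokens of $X$ with unmatched tokens of $X'$,
among those on $v$ and its descendants, as long as possible.
Once the lower endpoint of $e$ is processed, exactly $\min\{X[e],X'[e]\}$ pairs
lie below $e$.
A set without a pair thus has at most $\max\{X[e],X'[e]\}\leq d(e)$ tokens below
$e$, and at most $(X'[e]-X[e])^+$ tokens of $X'$ below $e$ remain unmatched.
For the top edge, the latter bound is attained.
\end{proof}

Capacities in a trunk are large.
We show that it suffices to respect them in expectation, provided that
variances are small.

\begin{lemma}\label{lem:trunk}
Let $Y$ be a random multiset of paths with a known mean vector $y$.
Assume that $y/(1+\eps^2)$ is a fractional flow, and that for some $\sigma\geq1$
we have $\Var\,Y(N)\leq\sigma\,y(N)$ for all $N\subseteq\PP$.
If $K\geq15\sigma L^8$, then in polynomial time we can delete members of $Y$,
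at most $O(\eps^2)\opt$ in expectation, so that the rest obeys the capacities in
the $K$-trunk.
\end{lemma}

\begin{proof}
Let $\eta=\eps^2$, $\gamma=\eta^2/6$ and $x=y/(1+\eta)$.
First keep each member of $Y$ independently with probability
$\theta=(1-\eta)/(1+\eta)$.
This deletes $2\eta|x|$ members in expectation.
The result $Y'$ has mean $(1-\eta)x$, and
\[
\Var\,Y'(N)=\theta^2\,\Var\,Y(N)+\theta(1-\theta)y(N)\leq\sigma\theta\,y(N)
\leq\sigma\,x(N).
\]

Let $\mu(e)$ be the sum, over all paths $P$, of $x(P)$ times the number of ends
of $P$ below $e$.
By (N2), $\mu(e)\leq c(e)+2Lc(e)\leq3c(e)/\eta$.
Give a trunk edge $e$ class $0$ if $\mu(e)\leq K$, and class $j\geq1$ if
$K(1+\gamma)^{j-1}<\mu(e)\leq K(1+\gamma)^j$.
Join each trunk edge to its parent edge if they have the same class, and call
the resulting groups \emph{segments}.
Each segment has a unique highest edge.
Since $\mu$ does not decrease towards the root, the subtrees below the highest
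edges of two segments of one class are disjoint.
Hence, within each class, the values of $\mu$ on these edges sum to at most
$2|x|$.
In particular, the number of segments of positive class is at most
\[
\sum_{j\geq1}\frac{2|x|}{K(1+\gamma)^{j-1}}
=\frac{2(1+\gamma)|x|}{\gamma K}\leq\frac{14|x|}{\eta^2K}.
\]

For a segment $\Gamma$, let $N_\Gamma$ be the set of paths that use an edge of
$\Gamma$.
Let $e^*$ be an edge of minimum capacity in $\Gamma$, and let
$c_\Gamma=c(e^*)>K$.
We claim that
\begin{equation}\label{eq:segment}
x(N_\Gamma)\leq(1+\eta/2)\,c_\Gamma .
\end{equation}
Let $e_1$ be the highest edge of $\Gamma$.
In class $0$, we have $x(N_\Gamma)\leq\mu(e_1)\leq K$.
In a positive class, no edge of $\Gamma$ has two child edges in $\Gamma$,
because $1+\gamma<2$.
So $\Gamma$ is a descending sequence of edges from $e_1$ to some edge $e_2$.
A path in $N_\Gamma$ that avoids $e^*$ has an end that is below $e_1$ but not
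below $e_2$.
Such paths have total $x$-value at most
$\mu(e_1)-\mu(e_2)\leq\gamma\mu(e^*)\leq\eta c_\Gamma/2$, which
proves~(\ref{eq:segment}).

For each segment in turn, delete members of $N_\Gamma$ until at most $c_\Gamma$
remain.
Afterwards all trunk capacities hold.
By~(\ref{eq:segment}), $\E\,Y'(N_\Gamma)\leq(1-\eta/2)c_\Gamma$.
The inequality $(z-a)^+\leq z^2/(4a)$ with $a=\eta c_\Gamma/2$ then gives
\[
\E\,(Y'(N_\Gamma)-c_\Gamma)^+\leq\frac{\Var\,Y'(N_\Gamma)}{2\eta c_\Gamma}
\leq\frac{\sigma\,x(N_\Gamma)}{2\eta c_\Gamma}.
\]
These bounds sum to at most $\sigma|x|/(\eta K)$ over class $0$, and each of the
others is at most $\sigma/\eta$.
The second phase therefore deletes at most
$15\sigma|x|/(\eta^3K)\leq\eta|x|$ members in expectation.
Finally, $|x|\leq2\,\opt$ by Theorem~\ref{thm:gvy}.
\end{proof}

Once the inner paths are fixed, the outer paths can be chosen almost optimally.

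\begin{lemma}\label{lem:outer}
Let $S$ be a flow consisting of inner paths, and let $m(S)$ be the maximum
number of outer paths that can be added to $S$ within the capacities.
There is a randomized polynomial-time procedure \textsc{Extend}$(S)$ that
returns a flow $A$ with $A^\inn=S$ and $\E|A^\out|\geq m(S)-O(\eps)\opt$.
\end{lemma}

\begin{proof}
Let $K=K_{L^2}$.
Let $\mathcal F$ be the family of sets $Y$ of outer paths such that
$\partial_HY$ fits $c-\ell_S$ in every $K$-branch $H$.
We formulate membership in $\mathcal F$ as in~\cite{KPP,Mad}.
Take a $0$-$1$ variable for each outer path, and an integer variable between $0$
and $c(e)-\ell_S(e)$ for each edge $e$ of a $K$-branch.
For each vertex $v$ in a $K$-branch, require that the variable of its parent
edge equal the sum of the variables of its child edges and of the outer paths
ending at $v$.
Each variable occurs in at most two equations, with coefficients $\pm1$.
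By Theorems~\ref{thm:ej} and~\ref{thm:gls}, we can maximize $|x|$ over the
points $x$ in the convex hull of $\mathcal F$ that obey the capacities in the
$K$-trunk, and we can sample a member $X$ of $\mathcal F$ with mean $x$.
The vector $x$ is a fractional flow, and $|x|\geq m(S)$.

We next reduce the variance.
Let $\tau=1/|\PP|$, start with $Y=\emptyset$, and repeat the following step
$L|\PP|$ times.
Draw a fresh sample $X$ and regard it as disjoint from $Y$.
In every $K$-branch $H$, apply Lemma~\ref{lem:pair} to $\partial_HY$ and
$\partial_HX$ with $d=c-\ell_S$.
Join two paths if an end of one is matched to an end of the other.
This gives a bipartite graph on $Y+X$ of maximum degree at most $2$.
Each of its stable sets belongs to $\mathcal F$ by Lemma~\ref{lem:pair}(i); in
particular, by (N1), it does not contain two copies of a path.
Form $Z$ by keeping each member of $X$ independently with probability $1-\eps$.
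In each component of the subgraph induced by $Y+Z$, independently keep the
$Z$-side with probability $\tau$ and the $Y$-side otherwise.
The kept paths form the new $Y\in\mathcal F$.

After $t$ steps, the mean of $Y$ is $(1-(1-\tau)^t)(1-\eps)x\leq x$.
Fix $N\subseteq\PP$, and let $v_t$ be the variance of $Y(N)$ after $t$ steps.
Given $Y$, $X$ and $Z$, the new value of $Y(N)$ has mean
$(1-\tau)Y(N)+\tau Z(N)$ and variance at most
\begin{equation}\label{eq:condvar}
\tau\sum_C\bigl(Y_C(N)^2+Z_C(N)^2\bigr),
\end{equation}
where $Y_C$ and $Z_C$ are the two sides of a component $C$.
Condition on $Y$, on $X$, and on a particular path being present in $Y+Z$.
To reach from this path the $j$-th next path of its own side in a given
direction, $j$ further members of $X$ must have been kept.
So its own side of its component has expected size at most
$1+2\sum_{j\geq1}(1-\eps)^j\leq2L$.
Thus~(\ref{eq:condvar}) has expectation at most $4L\tau\,x(N)$.
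Moreover, $Z$ is independent of $Y$, and
$\Var\,Z(N)\leq\E\,Z(N)^2\leq|\PP|\,x(N)$.
The law of total variance gives
\[
v_{t+1}\leq(1-\tau)^2v_t+\tau(1+4L)\,x(N),
\]
and hence $v_t\leq5L\,x(N)$ for all $t$.

The final mean $y$ satisfies $(1-2\eps)x\leq y\leq x$.
Since $K\geq\Lambda^2$, Lemma~\ref{lem:trunk} applies with $\sigma=10L$.
We return $S$ together with what remains of $Y$.
\end{proof}

\section{Main Lemma}\label{sec:main}

This section describes one step of the algorithm.
The step picks a few branches at random and replaces all paths that have an end
in them.
A new outer path then needs spare capacity only at its other end.
The lemma says that we gain new paths at the same rate as if they were copied
from an unknown flow $A^*$.

\begin{lemma}\label{lem:main}
Let $A$ and $A^*$ be flows, let $\alpha$ be the number of inner paths of $A^*$,
and let $0\leq j\leq L^2-L$.
Let $F'$ be a set of ends of outer paths of $A^*$ such that $F'\cap H$ fits
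$c-\ell_A$ in every $K_{j+L}$-branch $H$.
There is a randomized polynomial-time procedure \textsc{Refresh}$(A,j,\alpha)$,
which is given neither $A^*$ nor $F'$, with the following properties.
It determines an index $i$ with $j\leq i<j+L$, then picks each $K_i$-branch
independently with probability $\eps$, and returns a flow $A'$ such that
\begin{enumerate}
\item[\rm(i)] $A'$ and $A$ have the same inner paths in every $K_i$-branch that
is not picked, and
\[
\E|(A')^\inn|\geq(1-\eps)|A^\inn|+\eps\alpha;
\]
\item[\rm(ii)] $(A')^\out=(A^\circ\cup R^\circ)\setminus D$, where $A^\circ$
consists of the paths in $A^\out$ with no end in a picked branch, every path in
$R^\circ$ has exactly one end in a picked branch, and
\[
\E|R^\circ|\geq\eps|F'|-O(\eps^2)\opt,\qquad \E|D|=O(\eps^2)\opt.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Let $d=c-\ell_A$.
For a branch $b$, let $a_b=|\partial_bA|$ and $a^*_b=|\partial_bA^*|$, and let
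$v_b$ be the lower endpoint of its top edge.
We define a linear program for each $i$, show that one of these programs has a
large value, and round its solution.

\smallskip\noindent\emph{The linear program.}
Fix $i$ with $j\leq i<j+L$.
Call the $K_i$-branches \emph{small} and the $K_{i+1}$-branches \emph{large}.
An \emph{offer} of a small branch $b$ is a flow $\omega$ all of whose paths have
an end in $b$.
It has at most $K_i$ outer paths and, by (N2), at most $LK_i$ inner paths.
So there are polynomially many offers.

The offer $\omega$ places a \emph{far token} on the end outside $b$ of each of
its outer paths.
It also places $(|\omega^\out|-a_b)^+$ \emph{near tokens} on $v_b$.
For a large branch $H$, let $Z_H(\omega)$ be the set of these tokens in $H$,
recorded as a multiset of vertices.
By (N3), it consists of near tokens if $b\subseteq H$ and of far tokens
otherwise.

For each large branch $H$ we consider two families $\mathcal S$, namely the
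small branches inside $H$ and the small branches outside $H$.
An \emph{$(H,\mathcal S)$-pattern} is a tuple $(Z_b)_{b\in\mathcal S}$ of
multisets of vertices in $H$ whose sum fits $d$ in $H$.
A pattern has at most $K_{i+1}$ tokens in total, so there are polynomially many
patterns.

The variables of the program are the distribution of a random offer $\omega_b$
for each small branch $b$, and the distribution of a random pattern for each
pair $(H,\mathcal S)$.
Put $x(P)=\sum_b\Pr[P\in\omega_b^\out]$.
We maximize $|x|$ subject to the following constraints.
\begin{enumerate}
\item[(L1)] For every $(H,\mathcal S)$ and $b\in\mathcal S$, the entry $Z_b$ of
the random $(H,\mathcal S)$-pattern has the same distribution as
$Z_H(\omega_b)$.
\item[(L2)] $\sum_b\E|\omega_b^\inn|\geq\alpha$.
\item[(L3)] $x/2$ is a fractional flow.
\end{enumerate}
This is a linear program of polynomial size.
The procedure solves it for each $i$ and keeps an index with the largest value.

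\smallskip\noindent\emph{The value of the program.}
We show that the solution kept satisfies
\begin{equation}\label{eq:value}
|F'|-2\eps\cdot\opt\leq|x|\leq4\,\opt.
\end{equation}
The upper bound follows from (L3) and Theorem~\ref{thm:gvy}.
For the lower bound, let $\Delta_i$ be the sum of $(a^*_b-a_b)^+$ over the
$K_i$-branches $b$.
Since $\Delta_j-\Delta_{j+L}\leq2\,\opt$, some $i$ with $j\leq i<j+L$ satisfies
$\Delta_i-\Delta_{i+1}\leq2\eps\cdot\opt$.
We construct a solution for this $i$.

In each large branch $H$, apply Lemma~\ref{lem:pair} to $X=\partial_HA$ and
$X'=\partial_HA^*$, both of which fit $c$.
Let $U$ be the set of unmatched tokens of $X'$, and let $k_b$ be the number of
them in a small branch $b\subseteq H$.
By Lemma~\ref{lem:pair}(ii), $k_b\leq(a^*_b-a_b)^+$, and the sum of $k_b$ over
all small branches is $\Delta_{i+1}$.

Placing $k_b$ tokens on $v_b$ for each $b\subseteq H$ gives a set that fits $d$
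in $H$.
Indeed, an edge $e$ of $H$ with such a token below it is the top edge of a small
branch or belongs to no small branch.
So no inner path uses $e$, and the number of these tokens below $e$ is
$U[e]\leq c(e)-(\partial_HA)[e]=d(e)$ by~(\ref{eq:load}).

For each small branch $b$, take the outer paths of $A^*$ with one end in $b$ and
the other end in $F'$.
Over all $b$, this takes $|F'|$ paths, counted with multiplicity.
If more than $a_b+k_b$ paths are taken for $b$, drop the surplus.
This drops at most $(a^*_b-a_b)^+-k_b$ paths for $b$, and at most
$\Delta_i-\Delta_{i+1}$ in total.
Let $\omega_b$ consist, with probability $1$, of the remaining paths and the
inner paths of $A^*$ in $b$.

The offer $\omega_b$ has at most $k_b$ near tokens, so the near tokens in each
large branch $H$ form a pattern.
The far tokens in $H$ form a subset of $F'\cap H$.
They also form a pattern, because $H$ is contained in a $K_{j+L}$-branch.
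Thus (L1) holds.
Constraint (L2) holds with equality, and (L3) holds because each path of $A^*$
is in at most two offers.
This proves~(\ref{eq:value}).

\smallskip\noindent\emph{Rounding.}
We return to the index and the solution kept by the procedure.
Independently for each small branch $b$, draw an offer $\omega_b$ and pick $b$
with probability $\eps$.
In each picked branch $b$, replace the inner paths of $A$ by $\omega_b^\inn$.
No inner path is changed afterwards, so (i) follows from (L2).

Let $R$ be the multiset sum of $\omega_b^\out$ over the picked branches.
Then $\E|R|=\eps|x|$.
In each large branch, collect the tokens placed by the offers of the picked
branches, and greedily keep a maximum subset that fits $d$.
Call the other tokens \emph{lost}.
We obtain $R^\circ$ from $R$ by discarding
\begin{enumerate}
\item[(a)] as many paths of $\omega_b^\out$ as $b$ has lost near tokens, for
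each picked $b$;
\item[(b)] every path whose far token is lost; and
\item[(c)] every path with both ends in picked branches.
\end{enumerate}
By (c), $R^\circ$ has no repeated path.
Rule (c) applies to $\eps^2|x|$ members of $R$ in expectation.

To bound the number of lost tokens, fix a large branch $H$.
Let $r$ be the rank function for $d$ in $H$, and let
$n_H=\sum_b\E|Z_H(\omega_b)|$.
Let $W_p$ be the set of tokens collected in $H$ when each small branch is picked
with probability $p$ instead of $\eps$.
Let $W_p^{-b}$ be the part of $W_p$ that does not come from $b$.
The function $f(p)=\E\,r(W_p)$ is a polynomial with
\[
f'(p)=\sum_b\E\bigl[r(W_p^{-b}+Z_H(\omega_b))-r(W_p^{-b})\bigr].
\]
Draw the two random patterns of $H$ independently of everything else.
By (L1), we may replace $Z_H(\omega_b)$ by the entry $Z_b$ in this formula.
By submodularity, replacing $W_p^{-b}$ by $W_p$ then increases no term.
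For each of the two families $\mathcal S$, submodularity and monotonicity give
\[
\sum_{b\in\mathcal S}\bigl(r(W_p+Z_b)-r(W_p)\bigr)
\geq r\Bigl(\sum_{b\in\mathcal S}Z_b\Bigr)-r(W_p)
=\sum_{b\in\mathcal S}|Z_b|-r(W_p).
\]
Since $f(p)\leq\E|W_p|=p\,n_H$, we obtain
$f'(p)\geq n_H-2f(p)\geq(1-2p)n_H$, and so $f(\eps)\geq(\eps-\eps^2)n_H$.
Hence at most $\eps^2n_H$ tokens are lost in $H$ in expectation.
An offer has at most two tokens per outer path, so $\sum_Hn_H\leq2|x|$.
Together with~(\ref{eq:value}), this yields
\[
\E|R^\circ|\geq(\eps-3\eps^2)|x|\geq\eps|F'|-O(\eps^2)\opt.
\]

\smallskip\noindent\emph{Capacities in the large branches.}
Consider the new inner paths, the unchanged inner paths and
$A^\circ\cup R^\circ$, and let $e$ be an edge of a large branch.
If $e$ belongs to a picked branch $b$, then all these paths that use $e$ belong
to the flow $\omega_b$, and the capacity of $e$ holds.

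Otherwise the load of the inner paths on $e$ is unchanged.
In a picked branch $b$ below $e$, all $a_b$ old ends of outer paths are removed.
By (a), the number of new such ends in $b$ is at most $a_b$ plus the number of
near tokens kept on $v_b$.
By (b), every other new end of an outer path below $e$ holds a kept far token.
So the load on $e$ exceeds $\ell_A(e)$ by at most the number of kept tokens
below $e$, which is at most $d(e)$.

\smallskip\noindent\emph{Capacities in the trunk.}
The multiset $Y=A^\circ+R$ has mean $y=(1-\eps)^2A^\out+\eps x$.
By (L3),
\[
\ell_y\leq\bigl((1-\eps)^2+2\eps\bigr)c=(1+\eps^2)c.
\]
Fix $N\subseteq\PP$.
The number $A^\circ(N)$ is a sum of indicators, one for each path in
$A^\out\cap N$.
Two of them are independent unless their paths have ends in a common small
branch.
Each is therefore correlated with at most $2K_i$ indicators, itself included,
and $\Var\,A^\circ(N)\leq2K_i\,\E A^\circ(N)$.
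The number $R(N)$ is a sum of independent variables with values in $[0,K_i]$,
so $\Var\,R(N)\leq K_i\,\E R(N)$.
Hence $\Var\,Y(N)\leq4K_i\,y(N)$.

Since $K_{i+1}=60L^8K_i$, Lemma~\ref{lem:trunk} applies to the $K_{i+1}$-trunk
with $\sigma=4K_i$.
Let $D$ consist of the members of $A^\circ\cup R^\circ$ that it deletes.
After their removal all capacities hold, which completes the proof of (ii).
\end{proof}

\section{Algorithm Description}\label{sec:alg}

This section assembles the lemmas into an algorithm for normal instances.
One candidate solution uses outer paths only.
The other starts from the blocking flow and applies Lemma~\ref{lem:main} until
each end has been in a picked branch with probability about $1/3$.
The branches become smaller from round to round, so that no branch of the
current round is partly inside a branch picked earlier.

Let $u_t=(1-\eps)^t$, and let $T$ be the least integer with $u_T\leq2/3$.
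Then $T\leq L$ and $u_T=2/3-O(\eps)$.

\begin{algorithm}[ht]
\caption{\textsc{BlockAndRefresh}}
\begin{algorithmic}
\REQUIRE A normal instance $I=(G,\PP,c)$.
\ENSURE A flow in $I$.
\STATE $\widehat A:=\textsc{Extend}(\emptyset)$;
\STATE Compute the blocking flow $B$, and let $A_0:=\textsc{Extend}(B)$;
\FOR{$\alpha=0,1,\ldots,|\PP|$}
  \FOR{$t=0,1,\ldots,T-1$}
    \STATE $A_{t+1}:=\textsc{Refresh}(A_t,\,(L-1-t)L,\,\alpha)$;
    \STATE /* If all its linear programs are infeasible, go to the next $\alpha$. */
  \ENDFOR
  \STATE Record $A_T$;
\ENDFOR
\STATE Return a largest flow among $\widehat A$ and the recorded flows.
\end{algorithmic}
\end{algorithm}

\begin{lemma}\label{lem:ratio}
Algorithm \textsc{BlockAndRefresh} runs in polynomial time and returns a flow of
expected value at least $(18/31-O(\eps))\opt$.
\end{lemma}

\begin{proof}
The running time follows from Lemmas~\ref{lem:outer} and~\ref{lem:main}.
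Let $A^*$ be a maximum flow, with $\alpha$ inner paths and $\beta$ outer paths,
and consider the iteration for this $\alpha$.
Let $F$ be given by Lemma~\ref{lem:block}, and let $\varphi=|F|$.

Call an end \emph{untouched} at time $t$ if it lies in no branch picked in
rounds $0,\ldots,t-1$.
In each round, the branch containing a given end is picked with probability
$\eps$, whatever happened before.
So each end is untouched at time $t$ with probability $u_t$.
Let $w_t=\E|A_t^\inn|$ and $z_t=\E|A_t^\out|$.
Let $h_t$ be the expected number of ends of paths in $A_t^\out$ that are
untouched at time $t$, and let $g_t$ be the expected size of $R^\circ$ in round
$t$.

At least $\varphi-\beta$ outer paths of $A^*$ have both ends in $F$.
They form a flow together with $B$, by Lemma~\ref{lem:block}(i) in the branches
and by the feasibility of $A^*$ elsewhere.
Lemma~\ref{lem:outer} therefore gives
\begin{equation}\label{eq:start}
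z_0\geq\varphi-\beta-O(\eps)\opt,\qquad \E|\widehat A|\geq\beta-O(\eps)\opt.
\end{equation}

Consider round $t$, in which $j+L=(L-t)L$.
All earlier rounds used indices $i\geq(L-t)L$.
Thus each $K_{j+L}$-branch $H$ is either contained in a branch picked earlier or
disjoint from all such branches.
In the latter case, the inner paths of $A_t$ in $H$ are those of $B$, so both
$X=\partial_HA_t$ and $X'=F\cap H$ fit $c-\ell_B$ in $H$.
By Lemma~\ref{lem:pair}(ii) and~(\ref{eq:load}), some subset of $F\cap H$ of
size at least $|F\cap H|-|\partial_HA_t|$ fits $c-\ell_{A_t}$.
Let $F'$ be the union of these subsets.
It satisfies the assumption of Lemma~\ref{lem:main}, and
$\E|F'|\geq u_t\varphi-h_t$.

We apply Lemma~\ref{lem:main} conditionally on the earlier rounds and take
expectations.
Part (i) and $w_0=|B|$ give
\begin{equation}\label{eq:inner}
w_t\geq u_t|B|+(1-u_t)\alpha .
\end{equation}
A path of $A_t^\out$ belongs to $A^\circ$ with probability $(1-\eps)^2$, and a
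path of $R^\circ$ has at most one end that is untouched at time $t+1$.
Hence part (ii) gives
\begin{align}
g_t&\geq\eps(u_t\varphi-h_t)-O(\eps^2)\opt,\label{eq:g}\\
z_{t+1}&\geq(1-\eps)^2z_t+g_t-O(\eps^2)\opt,\label{eq:z}\\
h_{t+1}&\leq(1-\eps)^2h_t+g_t.\label{eq:h}
\end{align}
Subtract~(\ref{eq:z}) from~(\ref{eq:h}).
Since $h_0=2z_0$ and $t\leq L$, induction shows that
$h_t\leq z_t+u_t^2z_0+O(\eps)\opt$.
Substituting this into~(\ref{eq:g}) and then into~(\ref{eq:z}), we get
\[
z_{t+1}\geq(1-3\eps)z_t+\eps(u_t\varphi-u_t^2z_0)-O(\eps^2)\opt.
\]

To solve this recurrence, define
\[
\zeta(u)=\frac{u-u^3}{2}\,\varphi+(2u^3-u^2)\,z_0 .
\]
Then $\zeta(1)=z_0$.
As $\varphi\leq2\,\opt$ and $z_0\leq\opt$, expanding the powers of $1-\eps$
shows, for $0\leq u\leq1$, that
\[
\zeta((1-\eps)u)\leq(1-3\eps)\zeta(u)+\eps(u\varphi-u^2z_0)+O(\eps^2)\opt .
\]
By induction, $z_t\geq\zeta(u_t)-O(t\eps^2)\opt$.
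In particular, $z_T\geq(5\varphi+4z_0)/27-O(\eps)\opt$.
Using~(\ref{eq:inner}), then~(\ref{eq:start}), and then
Lemma~\ref{lem:block}(ii), we obtain
\begin{align*}
\E|A_T|&\geq\frac23|B|+\frac13\alpha+\frac{5\varphi+4z_0}{27}-O(\eps)\opt\\
&\geq\frac{2|B|+\varphi}{3}+\frac13\alpha-\frac4{27}\beta-O(\eps)\opt\\
&\geq\frac23\alpha+\frac{14}{27}\beta-O(\eps)\opt .
\end{align*}
The expected value of the output is therefore at least
\[
\frac{27}{31}\,\E|A_T|+\frac4{31}\,\E|\widehat A|
\geq\frac{18}{31}(\alpha+\beta)-O(\eps)\opt,
\]
and $\alpha+\beta=\opt$.
\end{proof}

Combining Lemmas~\ref{lem:normal} and~\ref{lem:ratio}, and dividing $\eps$ by a
suitable constant, we arrive at our result.

\begin{theorem}\label{thm:main}
For every fixed $\eps>0$, there is a randomized polynomial-time algorithm that,
given a tree with nonnegative integer edge capacities and a list of vertex
pairs, finds a feasible integral multicommodity flow of expected value at least
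$\opt/(31/18+\eps)$.
\end{theorem}

\section{Concluding Remarks}\label{sec:concl}

We have shown that maximum integral multicommodity flow in trees can be
approximated within a ratio smaller than $2$.
The gain comes from optimal paths that a blocking flow obstructs at only one
end.
The greedy analysis counts these paths as lost, whereas random replacement of
branches recovers a constant fraction of their number.
The exponent of the running time grows very quickly with $1/\eps$, and we have
not tried to reduce it.

Our guarantee compares the output with the integral optimum, and so it gives no
new bound on the ratio $\lp/\opt$.
The cutting step in Lemma~\ref{lem:normal} and the exchange in
Lemma~\ref{lem:block} both count paths, and the proof does not cover weighted
pairs.
Natural next questions are whether a ratio below $2$ is possible with weights,
and whether the ratio $3/2$ can be reached without them.

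\end{document}
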